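\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hf}{\frac{1}{2}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\begin{document}

\title[Yang-Mills in 3D]{\bf Almost optimal local well-posedness for the (3+1)-dimensional Yang-Mills equations}
\author{Claude}
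\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local well-posedness of the Yang-Mills equations in 3+1 dimensions for large data in $H^s\times H^{s-1}$ in the whole subcritical range $s>\hf$. The gauge is of Coulomb type at high frequencies and temporal at low frequencies. The previously known range $s>\frac34$ goes back to Tao, and the range $s>\hf$ was known for the abelian Maxwell-Klein-Gordon system by work of Machedon and Sterbenz. We write the equations as a quadratic system of Weyl spinors and solve it in the sum of a wave-Sobolev space and a space of slowly dispersing fields, which are generated by pairs of waves of higher frequency.
\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35Q40, 35L70, 70S15}

\section{Introduction and main results}
\noindent Let $G$ be a compact matrix group with Lie algebra $\mathfrak g$. We study the Yang-Mills equations
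\begin{equation}\label{YM}
D^{\alpha}F_{\alpha\beta}=0
\end{equation}
for a potential $A_\alpha:\R^{1+3}\to\mathfrak g$, where
$$F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]\,,\qquad D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]\,.$$
The metric is $diag(-1,1,1,1)$ and $\partial_0=\partial_t$. Repeated indices are summed, Greek ones from $0$ to $3$ and Latin ones from $1$ to $3$. The Cauchy data $(A_j,F_{0j})(0)=(a_j,e_j)$ have to obey the Gauss law
\begin{equation}\label{Gauss}
\partial_je_j+[a_j,e_j]=0\,.
\end{equation}
We denote by $\cD^s$ the set of all $(a,e)\in H^s(\R^3)\times H^{s-1}(\R^3)$ which fulfill (\ref{Gauss}), and by $\cD^s_R$ the subset of those with norm less than $R$. The scaling $A\to TA(Tt,Tx)$ singles out $s=\hf$ as the critical exponent.

Solutions are mapped to solutions by the gauge transformations
$$A_\alpha\to gA_\alpha g^{-1}-\partial_\alpha g\,g^{-1}\,,\qquad F_{\alpha\beta}\to gF_{\alpha\beta}g^{-1}$$
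with $G$-valued $g$. The induced action on the data is written $g\cdot(a,e)$. On the time interval $[-T,T]$ we fix the gauge by
\begin{equation}\label{gauge}
P_{>1/T}\,\partial_jA_j=0\,,\qquad P_{\le1/T}\,A_0=0\,,
\end{equation}
where $P_{>1/T}$ and $P_{\le 1/T}$ are sharp cutoffs in the spatial frequency. Thus the Coulomb condition is imposed at high frequencies and the temporal condition at low frequencies, somewhat as in the caloric-temporal gauge of Oh \cite{O}. In contrast to the Coulomb gauge this is possible for large data.

We briefly review what is known. Global solutions were constructed by Eardley and Moncrief \cite{EM} for regular data and by Klainerman and Machedon \cite{KM} for $s=1$. Other treatments of $s=1$ are due to Oh \cite{O} and to Selberg and Tesfahun \cite{ST}. Tao \cite{T} obtained local well-posedness for $s>\frac34$ and small data in temporal gauge. Oh and Tataru \cite{OT} removed the smallness assumption, and Gavrus \cite{G} showed that these solutions are global if $s>\frac56$. The results of Tesfahun \cite{Te} and Pecher \cite{P1} in Lorenz gauge require more regularity of the curvature than Tao's. The scaling limit has been approached in other classes of data, namely in Fourier-Lebesgue spaces by Pecher \cite{P2} and under additional angular regularity by Hong \cite{H}. In 4+1 dimensions even the critical case is understood, see \cite{KrT}.

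For the Maxwell-Klein-Gordon system in 3+1 dimensions and Coulomb gauge, Cuccagna's condition $s>\frac34$ in \cite{C} was lowered to $s>\hf$ by Machedon and Sterbenz \cite{MS}. They also found that the standard model equations break down for $\hf<s<\frac34$. The question whether one can go below $\frac34$ for Yang-Mills is raised in \cite{T}, and the extension to $s>\hf$ is recorded as an open problem in \cite{G}, Section 1.1.

In this paper we prove local well-posedness of (\ref{YM}),(\ref{gauge}) for every $s>\hf$, with no assumption on size or symmetry of the data. Our starting point is the scheme of Tao \cite{T} and of Pecher's work \cite{P} on the (2+1)-dimensional Maxwell-Klein-Gordon equations. There the potential is the sum of a function in a wave-Sobolev space and a non-dispersive function adapted to the plane $\tau=0$. Our solution also has two components, but the second one is adapted to null planes. Heuristically, a charged wave packet of high frequency drags along a field of lower frequency, which moves with the packet and disperses no faster than the packet does. We call such a field a beam. In the abelian case beams carry no charge and can be eliminated by one substitution. For Yang-Mills they interact with waves and with each other to all orders. The main new observation (Proposition \ref{Prop.product}) is that no further objects arise in this way: the product of a beam with a wave, or with another beam, is again dominated by products of just two waves.

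Several ingredients are taken from earlier work. The spinor form of the equations is classical \cite{PR}, and the curvature is treated as a separate unknown as in \cite{ST}. The null structure of the Dirac projections was discovered by d'Ancona, Foschi and Selberg \cite{AFS1}. The four-wave estimate in Proposition \ref{Prop.linear} is a counterpart of the central estimates of \cite{MS} and \cite{AFS2}. Superpositions over null directions occur in Tataru's spaces for wave maps \cite{Ta}. We also need the improved Strichartz estimate of Klainerman and Tataru \cite{KT}.

The Fourier transform is denoted by $\,\widehat{\cdot}\,$, with variables $\zeta=(\tau,\xi)$. We put $\xi^\circ=\xi/|\xi|$ and $\la\cdot\ra=(1+|\cdot|^2)^{\hf}$, and we ignore factors of $2\pi$. The letters $\lambda,\mu,\nu$ stand for dyadic numbers $\ge1$. $P_\mu$ is the sharp cutoff to $\mu/2<|\xi|\le\mu$ if $\mu\ge2$, whereas $P_1=P_{\le1}$ and $P_h=1-P_1$. We fix
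$$0<\delta\ll\gamma\ll s-\tfrac12\,,\qquad b=\tfrac12+\delta\,,$$
and write $\mu^{a+}$ for $\mu^{a+C\delta}$ with an absolute constant $C$. The space $\cH^s$ has the norm $\||\nabla|^{\frac34}a\|_{H^{s-\frac34}}$.

Next we reformulate the equations for $T=1$. Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, so that $(\sigma\cdot x)(\sigma\cdot y)=x\cdot y+i\sigma\cdot(x\times y)$. With $E^A_j=F_{0j}$ and $B^A_j=\hf\epsilon_{jkl}F_{kl}$ the equations (\ref{YM}) and the Bianchi identity read
$$D\cdot E^A=0\,,\ \ D_0E^A=-D\times B^A\qquad\mbox{and}\qquad D\cdot B^A=0\,,\ \ D_0B^A=D\times E^A\,.$$
Together they say that $\Phi=\sigma\cdot(E^A-iB^A)$ solves $(D_0+\sigma\cdot D)\Phi=0$. In the gauge (\ref{gauge}) we also have $P_h\Delta A_\beta=P_h\partial_j(F_{j\beta}-[A_j,A_\beta])$.

This suggests the following system for two unknowns $\Phi,\Psi$ with values in $\C^{2\times2}\otimes_{\R}\mathfrak g$. For a $2\times 2$ matrix $M$ let $M^\sharp=\mathrm{tr}\,M-M$ be its adjugate and $\re M=\hf(M+M^*)$. These operations act on the first factor of the tensor product, and $[M\otimes X,M'\otimes X']:=MM'\otimes[X,X']$. We define $\mathfrak g$-valued functions $A_\alpha,E_j,B_j,\varphi_1,\varphi_2$ by
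\begin{equation}\label{defA}
{\bf A}=A_0+\sigma\cdot A=\re\Psi^\sharp\,,\qquad \Phi=\varphi+\sigma\cdot(E-iB)\,,\quad\varphi=\varphi_1+i\varphi_2\,,
\end{equation}
and consider
\begin{align}
\label{S1}
(\partial_t+\sigma\cdot\nabla)\Phi&=-[{\bf A},\Phi]\,,\qquad\Phi(0)=\Phi_0:=\sigma\cdot(e-iB^a)\,,\\
\label{S2}
P_h\Psi&=-P_h\Delta^{-1}\partial_j\big(\Phi\sigma_j+[A_j,\Psi]\big)\,,\\
\label{S3}
P_1\Psi&=-\sigma_jP_1\Big(a_j+\int_0^t(E_j-[A_0,A_j])\,dt'\Big)\,.
\end{align}
We shall verify in Section 3 that its solutions yield solutions of (\ref{YM}),(\ref{gauge}).

\begin{theorem}\label{Theorem}
Assume $\hf<s\le\frac34$ and $R\ge1$, and let $T=c\,R^{-1/(s-\hf)}$, where $c=c(s,G)>0$ is sufficiently small.\\
1. For every $(a,e)\in\cD^s_R$ there exist $g:\R^3\to G$ with $g-1\in H^{s+1}$ and a distributional solution $A$ of (\ref{YM}),(\ref{gauge}) with Cauchy data $g\cdot(a,e)$, such that
$$A_\alpha\in C^0([-T,T],H^s(\R^3))\,,\qquad F_{\alpha\beta}\in C^0([-T,T],H^{s-1}(\R^3))\,.$$
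The map $(a,e)\mapsto(g-1,A,F)$ is Lipschitz continuous from $\cD^s_R$ to these spaces. If $P_{>1/T}\dv a=0$, then $g=1$.\\
2. For data in $\cD^s_R\cap\cD^r$ with $r>s$ these conclusions hold with $r$ in place of $s$ on the same time interval, the dependence being Lipschitz on bounded sets. For data in $\cD^s_R\cap\cD^\infty$ we have $A\in C^\infty([-T,T],H^\infty)$, and $A$ is the only solution of (\ref{YM}),(\ref{gauge}) in this class with data $g\cdot(a,e)$.\\
3. The set $\cD^s_R\cap\cD^\infty$ is dense in $\cD^s_R$. Hence the solution map of part 1 is the unique continuous extension of the solution map for smooth data.
\end{theorem}
\noindent{\bf Remarks:}
\begin{itemize}
\item By part 2 all exponents $s>\hf$ are covered. The dependence of $T$ on $R$ is the one predicted by scaling.
\item Applying the time independent transformation $g^{-1}$ we obtain a solution of (\ref{YM}) of the same regularity with the prescribed data $(a,e)$.
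\item For rough data uniqueness is meant in the sense of part 3. We make no assertion about unconditional uniqueness, the pure temporal gauge, or $s=\hf$.
\end{itemize}

We close this section with the estimates which we take from the literature. The multiplication law in three dimensions states that $H^{s_1}\cdot H^{s_2}\subset H^{-s_0}$, if $s_0+s_1+s_2>\frac32$ and $s_i+s_j\ge0$ for $i\neq j$. For $a\in\cH^s$ we have $\widehat{P_1a}\in L^1$ and $P_1a\in L^4$. Therefore, for $s-1\le k\le s+1$,
\begin{equation}\label{SML}
\cH^s\cdot\cH^s\subset H^{s-1}\,,\qquad\cH^s\cdot H^k\subset H^{k-1}\,,\qquad H^{s+1}\cdot H^k\subset H^k\,.
\end{equation}
If $\widehat f$ is supported in $\la\xi\ra\sim\lambda$ and in a cube of side $\nu\lesssim\lambda$, then by \cite{KT}, Appendix, and Bernstein's inequality
\begin{equation}\label{KT}
\|e^{\pm it|\nabla|}f\|_{L^q_tL^\infty_x}\lesssim\nu^{\frac32-\frac2q}\lambda^{\frac1q}\|f\|_{L^2}\qquad(q>2)\,.
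\end{equation}

By a phase we mean one of the functions $\phi(\xi)=\pm|\xi|$ or $\phi(\xi)=\omega\cdot\xi$ with $\omega\in S^2$. In each case $|\nabla\phi|=1$ and $\phi=\xi\cdot\nabla\phi$. For functions $w=w(\zeta)$ we put
$$\|w\|_\phi=\|\la\tau+\phi(\xi)\ra^bw\|_{L^2}\,,\qquad\|w\|_\pm=\|w\|_{\pm|\xi|}\,,\qquad\|w\|_*=\|w\|_{L^2_\xi L^1_\tau}\lesssim\|w\|_\phi\,.$$
Supports of such functions always refer to the variable $\xi$.

\begin{lemma}\label{Lemma.basic}
Let $u,w\ge0$ be functions of $\zeta$.\\
1. Suppose that $|\mathrm{supp}\,u\cap(\xi-\mathrm{supp}\,w)|\le V$ for all $\xi$, or that the norm on the left is restricted to a $\xi$-set of measure $V$. Then
\begin{equation}\label{CS}
\|u*w\|_{L^2}\le V^{\hf}\|u\|_{L^2}\|w\|_*\,.
\end{equation}
2. Let $u$ be supported in $\la\xi\ra\sim\lambda$ and $\nu\lesssim\lambda$. Suppose that $u$, or $w$, or the norm on the left is restricted to a ball of radius $O(\nu)$. Then
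\begin{equation}\label{Str}
\|u*w\|_{L^2}\lesssim\nu^{\hf+}\lambda^{\hf}\|u\|_\pm\|w\|_*\,.
\end{equation}
\end{lemma}
\begin{proof}
For (\ref{CS}) use Young's inequality in $\tau$ and Cauchy-Schwarz in $\xi$. In (\ref{Str}) we may assume by orthogonality that $u$ is supported in a cube of side $\nu$. On a unit time interval (\ref{KT}) with $q=2+\delta$ gives an $L^2_tL^\infty_x$-bound with constant $\nu^{\hf+}\lambda^\hf$. We apply the transfer principle and sum the squares over the unit intervals, which is possible in $H^b_t$. Thus $\|\mathcal F^{-1}u\|_{L^2_tL^\infty_x}\lesssim\nu^{\hf+}\lambda^\hf\|u\|_\pm$. Finally $\|\mathcal F^{-1}w\|_{L^\infty_tL^2_x}\lesssim\|w\|_*$.
\end{proof}

\section{Function spaces and basic estimates}
For $\omega\in S^2$ let $\Pi_\omega=\hf(1+\sigma\cdot\omega)$. Every $z\in\C^2\setminus\{0\}$ lies in the range of exactly one of these orthogonal projections, and we call the corresponding $\omega=\omega(z)$ the direction of $z$. One has
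\begin{equation}\label{spin}
|\Pi_{-\omega}z|=\tfrac12|\omega-\omega(z)|\,|z|\,,\qquad|\det(z,z')|=\tfrac12|\omega(z)-\omega(z')|\,|z|\,|z'|\,.
\end{equation}
The antilinear isometry $\cC(z^1,z^2)=(-\overline{z^2},\overline{z^1})$ fulfills $\cC^2=-1$, $\cC\Pi_\omega=\Pi_{-\omega}\cC$ and $\la\cC z,z'\ra=\overline{\det(z,z')}$. It acts on $\C^2$-valued functions by $\widehat{\cC f}(\zeta)=\cC\widehat f(\zeta)$. The wave-Sobolev norms of such functions are
$$\|\psi\|_{X^a}^2=\sum_\pm\|\la\tau\pm|\xi|\ra^a\,\Pi_{\pm\xi^\circ}\widehat\psi\|_{L^2}^2\,.$$
For a given frequency $\mu$ we abbreviate
$$h=h(\zeta,\omega)=\tau+\omega\cdot\xi\,,\qquad\kappa=\kappa(\xi,\omega)=\mu^\hf+|\xi\times\omega|\,.$$
We shall use the elementary relations
\begin{align}
\label{el1}
\tau\pm|\xi|&=h\pm\tfrac12|\xi|\,|\omega\mp\xi^\circ|^2\,,\\
\label{el2}
|(\omega-\omega')\cdot\xi|&\le|\omega-\omega'|\,|\xi\times\omega|+|\omega-\omega'|^2|\xi|\qquad(\omega,\omega'\in S^2)\,.
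\end{align}

Two functions $u,v\ge0$ and a sign define for each $\zeta$ a measure $\rho(\zeta,d\omega)$ on $S^2$ by
\begin{equation}\label{density}
\int f(\omega)\,\rho(\zeta,d\omega)=\int f(\xi'^\circ)\,u(\zeta'\pm\zeta)\,v(\zeta')\,d\zeta'\,.
\end{equation}
We put $\|\rho\|=\|u\|_+\|v\|_+$. A {\it density} is a countable sum of such terms, and $\|\rho\|$ is then the sum of their norms. Its total mass is $|\rho|(\zeta)=\rho(\zeta,S^2)$. We say that it has {\it height} $\ge L$, if all the functions $v$ are supported in $|\xi'|\ge L$. Exchanging $u$ and $v$ and reversing the sign does not change $|\rho|$. If $m_u$ and $m_v$ are the values of $\tau+|\xi|$ at the points $\zeta'\pm\zeta$ and $\zeta'$, then for $\omega=\xi'^\circ$ and $|\xi|\le|\xi'|/2$
\begin{equation}\label{res}
\pm h=m_u-m_v+O\big(|\xi\times\omega|^2/|\xi'|\big)\,.
\end{equation}
We fix a large absolute constant $C_0$.

\begin{Def}
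Let $\psi=P_\mu\psi$ and $f=P_\mu f$ be $\C^2$-valued. We call $\psi$ a beam and $f$ a current, if
$$\widehat\psi(\zeta)=\mu^{-\hf}\int\kappa^{-1}\,\Pi_\omega z(\zeta,\omega)\,\rho(\zeta,d\omega)\,,\qquad\widehat f(\zeta)=\mu^{-\hf}\int\Pi_{-\omega}z(\zeta,\omega)\,\rho(\zeta,d\omega)\,,$$
respectively, where $z$ is measurable with $|z|\le1$ and $\rho$ has height $\ge C_0\mu$. The norms $\|\psi\|_{\cB_\mu}$ and $\|f\|_{\cJ_\mu}$ are the infima of $\|\rho\|$ over these representations. Moreover
$$\|\psi\|_{M_\mu}=\sup_{\|f\|_{\cJ_\mu}\le1}|\la\psi,f\ra|=\sup_\rho\ \mu^{-\hf}\iint|\Pi_{-\omega}\widehat\psi(\zeta)|\,\rho(\zeta,d\omega)\,d\zeta\,,$$
where $\rho$ runs over the densities of height $\ge C_0\mu$ with $\|\rho\|\le1$. Finally
\begin{align*}
\|\psi\|_{Z_\mu}&=\|\psi\|_{X^b+\cB_\mu}+\mu^{-\gamma}\|\psi\|_{M_\mu}\,,\\
\|\psi\|_{S_\mu}&=\inf_{\psi=\psi'+\psi''}\big(\|\psi'\|_{X^b}+\mu^\gamma\|\psi''\|_{\cB_\mu}\big)+\mu^{-\gamma}\|\psi\|_{M_\mu}\,,\\
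\|f\|_{N_\mu}&=\inf_{f=f'+f''}\big(\|f'\|_{X^{b-1}}+\mu^{\frac32\gamma}\|f''\|_{\cJ_\mu}\big)+\mu^{-\frac\gamma2}\|f\|_{Z_\mu^*}\,,
\end{align*}
where $f\in L^2$ and $\|f\|_{Z_\mu^*}=\sup\{|\la f,\psi\ra|:\|\psi\|_{Z_\mu}\le1\}$. The space $S^k$ has the norm $(\sum_\mu\mu^{2k}\|P_\mu\psi\|_{S_\mu}^2)^\hf$, and $\cS^s$ has the norm $\|P_h\psi\|_{S^s}+\||\nabla|^{\frac34}P_1\psi\|_{X^b}$.
\end{Def}

The norms of $\cB_\mu$ and $\cJ_\mu$ are countably subadditive, since densities can be added. They control the $L^2$-norm by (\ref{emb}) and (\ref{flip}) below. Hence $S^k$ and $\cS^s$ are Banach spaces. Bounded scalar Fourier multipliers and the reflection $\zeta\to-\zeta$ act boundedly on $X^b$, $\cB_\mu$, $\cJ_\mu$ and $M_\mu$, uniformly in $\mu$. So does multiplication by $\chi(t)\in C_0^\infty(\R)$, as one sees by convolving $u$ in $\tau$ with $|\widehat\chi(\pm\,\cdot)|$.

A {\it box} with parameters $(\omega_0,\ell,\mu,K)$, where $\ell\ge C_0\mu$ and $\mu^\hf\le K\le2\mu$, is the set
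$$\{\xi:\ |\xi\cdot\omega_0-\ell|\le4\mu\,,\ |\xi\times\omega_0|\le4K\}\,.$$
On it we have $|\xi^\circ-\omega_0|\lesssim K/\ell$ and $0\le|\xi|-\omega_0\cdot\xi\lesssim K^2/\ell$. A {\it box density} is a single term (\ref{density}) with $u$ and $v$ supported in one box. For every density $\rho$ of height $\ge L\ge C_0\mu$ there are box densities $\rho_j$ of height $\ge L$ with parameters $(\omega_j,\ell_j,\mu,K_j)$, $\ell_j\ge L$, such that
\begin{equation}\label{box}
1_{|\xi|\le\mu}\,\kappa^{-1}\rho\le\sum_jK_j^{-1}\rho_j\,,\qquad\sum_j\|\rho_j\|\lesssim\mu^{0+}\|\rho\|\,.
\end{equation}
Indeed, restrict to $K/2<\kappa\le K$ for one of the $O(\log2\mu)$ dyadic values of $K$. Cut $v$ into shells $\ell\le|\xi'|<\ell+\mu$ and these into sectors $|\xi'^\circ-\omega_0|\le K/\ell$. Then $\xi'$ and $\xi'\pm\xi$ lie in the corresponding box. For fixed $K$ the boxes have bounded overlap, so that Cauchy-Schwarz gives (\ref{box}).

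\begin{lemma}\label{Lemma.bil}
Let $u\ge0$ be supported in a box $(\omega_0,\ell,\mu,K)$ and $w\ge0$ in a ball of radius $O(\nu)$, $\nu\lesssim\mu$. Let $\phi$ be a phase, $\|u\|_+=\|w\|_\phi=1$ and $\theta(\xi)=K/\ell+|\nabla\phi(\xi)-\omega_0|$. Then
\begin{equation}\label{bil1}
\|u*(\theta^\hf w)\|_{L^2}\lesssim\mu^{0+}(\nu K)^\hf\,,\qquad\|u*(\theta w)\|_{L^2}\lesssim\mu^{0+}K\,.
\end{equation}
If $K\le K'\lesssim\mu$, $m_1=\tau_1+|\xi_1|$, $m_2=\tau_2+\phi(\xi_2)$ and $\theta=\theta(\xi_2)$, then
\begin{equation}\label{bil2}
\Big\|\int_{\zeta_1+\zeta_2=\zeta}\big(\la m_1\ra+\la m_2\ra+\theta K'+\theta^2\nu\big)^bu(\zeta_1)w(\zeta_2)\Big\|_{L^2_\zeta}\lesssim\mu^{0+}(\nu KK')^\hf\,.
\end{equation}
\end{lemma}
\begin{proof}
We may apply (\ref{CS}) with $V\lesssim\nu K^2$ and (\ref{Str}) with $\lambda\sim\ell$. The first of these proves (\ref{bil1}) for the part of $w$ where $\theta\lesssim1/\mu$, and the second for the part where $\theta\lesssim K/\ell$. The rest splits into $O(\log2\mu)$ pieces, on each of which $\nabla\phi$ lies in a cap of radius $\alpha/100$ with center $\omega_1$, where $\alpha=|\omega_1-\omega_0|\sim\theta\gg K/\ell$.

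For such a piece we fix the values of $m_1$ and $m_2$, which is allowed since $b>\hf$. By Cauchy-Schwarz $\|u*w\|_{L^2}^2$ is then bounded by
$$\sup_{\tau,\xi}\int_{\Omega}\delta\big(\tau+|\xi_1|+\phi(\xi-\xi_1)\big)\,d\xi_1\,.$$
Here $\Omega$ is the convex set of all $\xi_1$ in the box for which $\xi-\xi_1$ lies in the ball and $\nabla\phi(\xi-\xi_1)$ in the cap. The argument of $\delta$ has the gradient $\xi_1^\circ-\nabla\phi$. Its component in the direction of $\omega_0-\omega_1$ is $\gtrsim\alpha$, and the projection of $\Omega$ along this direction has area $\lesssim\nu K$. Its component in the direction $\omega_0$ equals $\hf|\nabla\phi-\omega_0|^2-\hf|\xi_1^\circ-\omega_0|^2\gtrsim\alpha^2$, and the projection along $\omega_0$ has area $\lesssim K^2$. So the integral is $\lesssim\min(\nu K/\alpha,K^2/\alpha^2)$, which proves (\ref{bil1}).

In (\ref{bil2}) we treat $\la m_1\ra^b$ and $\la m_2\ra^b$ by (\ref{CS}), and the other two terms by (\ref{bil1}).
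\end{proof}

\begin{lemma}\label{Lemma.dens}
A box density with parameters $(\omega_0,\ell,\mu,K)$ fulfills
\begin{equation}\label{E0}
\big\||\rho|\big\|_{\omega_0\cdot\xi}\lesssim\mu^{\hf+}K\|\rho\|\,.
\end{equation}
For arbitrary densities $\rho,\rho'$ of height $\ge C_0\mu$ we have
\begin{align}
\label{E1}
\Big\|\int\la h\ra^b\kappa^{-1}\rho(\zeta,d\omega)\Big\|_{L^2(|\xi|\le\mu)}&\lesssim\mu^{\hf+}\|\rho\|\,,\\
\label{E2}
\int_{|\xi|\le\mu}\iint\frac{|\omega-\omega'|}{\kappa(\xi,\omega)}\,\rho(\zeta,d\omega)\,\rho'(\zeta,d\omega')\,d\zeta&\lesssim\mu^{1+}\|\rho\|\,\|\rho'\|\,.
\end{align}
\end{lemma}
\begin{proof}
By (\ref{box}) we may assume that $\rho$ is a box density and replace $\kappa$ by $K$. Then $|\xi\times\omega_0|\lesssim K$, and both $h$ and $\tau+\omega_0\cdot\xi$ equal $\pm(m_u-m_v)+O(K^2/\ell)$. Thus (\ref{E0}) and (\ref{E1}) follow from (\ref{bil2}) with $w=v(-\,\cdot)$, $\phi=-|\xi|$, $\nu=\mu$ and $K'=K$.

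In (\ref{E2}) we may also assume by orthogonality that $\rho'$ is given by one pair $u',v'$, supported in a ball of radius $O(\mu)$ at distance $\ell'\gtrsim C_0\mu$ from the origin. Let $\theta$ be as in Lemma \ref{Lemma.bil} with $\phi=|\xi|$, so that $|\omega-\omega'|\lesssim\theta(\xi')$. We have
$$|(\xi'\pm\xi)^\circ-\xi'^\circ|\lesssim|\xi\times\xi'^\circ|/\ell'\lesssim(K+\mu\,\theta(\xi'))/\ell'\,.$$
Since $C_0$ is large, this gives $\theta(\xi')\lesssim\theta(\xi'\pm\xi)+K/\ell'$, and therefore
$$|\omega-\omega'|\lesssim\theta(\xi')^\hf\,\theta(\xi'\pm\xi)^\hf+K/\ell'\,.$$
Now only the total mass of $\rho$ is involved, so we may assume that $\rho$ and $\rho'$ carry the same sign. We regroup the four factors by means of
$$\int|\rho|\,|\rho'|\,d\zeta=\int(u*v')\,(v*u')\,d\zeta\,.$$
For the first term we use this with $\theta^\hf u'$, $\theta^\hf v'$ in place of $u'$, $v'$ and apply (\ref{bil1}). For the second term we apply (\ref{Str}) to $u'$ and $v'$ with $\lambda\sim\ell'$. Both times the result is $\mu^{1+}K\|\rho\|\|\rho'\|$.
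\end{proof}

By (\ref{box}), (\ref{E0}), (\ref{spin}) and (\ref{E2}) we obtain for $\psi=P_\mu\psi$
\begin{equation}\label{emb}
\|\widehat\psi\|_{L^2}+\|\widehat\psi\|_*+\|1_{|\tau|\ge2\mu}\la\tau\ra^b\widehat\psi\|_{L^2}+\|\psi\|_{M_\mu}\lesssim\mu^{0+}\|\psi\|_{\cB_\mu}\,.
\end{equation}
The first three terms are also bounded by $\|\psi\|_{X^b}$, hence by $\|\psi\|_{S_\mu}$ and by $\mu^{0+}\|\psi\|_{Z_\mu}$. These facts are included when we quote (\ref{emb}). In particular $S^k\subset C^0(\R,H^k)$ and $\cS^s\subset C^0(\R,\cH^s)$. Since $\kappa\le2\mu$ we also have
\begin{equation}\label{flip}
\|\cC f\|_{\cB_\mu}\le2\mu\|f\|_{\cJ_\mu}\,.
\end{equation}

\begin{lemma}\label{Lemma.height}
Every beam $\psi$ with density $\rho$ is the sum of a function with $X^b$-norm $\lesssim\mu^{0+}\|\rho\|$ and a beam whose density has height $\ge C_0^3\mu$ and norm $\le\|\rho\|$.
\end{lemma}
\begin{proof}
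We split the functions $v$ at $|\xi'|=C_0^3\mu$. For the lower part (\ref{Str}) gives $\||\rho|\|_{L^2}\lesssim\mu^{1+}\|\rho\|$. Because $|\omega+\xi^\circ||\omega-\xi^\circ|=2|\omega\times\xi^\circ|\lesssim\kappa/\mu$, we infer from (\ref{spin}) and (\ref{el1}) that
$$\la\tau\pm|\xi|\ra^b\,|\Pi_{\pm\xi^\circ}\Pi_\omega|\,\kappa^{-1}\lesssim\la h\ra^b\kappa^{-1}+\mu^{b-1}\,.$$
It remains to use (\ref{E1}).
\end{proof}

Let $\cG=(1+\partial_t+\sigma\cdot\nabla)^{-1}$, with symbol $\cG(\zeta)=\sum_\pm(1+i(\tau\pm|\xi|))^{-1}\Pi_{\pm\xi^\circ}$. The next result says that a current generates a wave and a beam.

\begin{prop}\label{Prop.linear}
We have $\|\cG f\|_{X^b+\cB_\mu}+\|\cG f\|_{M_\mu}\lesssim\mu^{0+}\|f\|_{\cJ_\mu}$. The same holds for the adjoint $\cG^*$.
\end{prop}
\begin{proof}
The last claim follows from the first by reflection. Let $f$ be represented by $\rho$ with $\|\rho\|=1$. We split the representing integral by means of the set
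$$\cE=\{(\zeta,\omega):\ 8\mu\la h\ra\le|\xi\times\omega|^2\}\,.$$
{\bf 1.} On $\cE$ we have $|\tau|\lesssim\mu$ and $|\xi|^2-\tau^2=|\xi\times\omega|^2+h(2\omega\cdot\xi-h)\sim\kappa^2$. If $\xi^\perp$ is the part of $\xi$ orthogonal to $\omega$, then
\begin{equation}\label{G}
\cG(\zeta)\Pi_{-\omega}=\frac{-i\,\Pi_\omega\,\sigma\cdot\xi^\perp+(1+ih)\Pi_{-\omega}}{(1+i\tau)^2+|\xi|^2}\,,
\end{equation}
and the denominator has modulus $\gtrsim\kappa^2$. So the first term produces a beam of norm $O(1)$. The second term is $O(\la h\ra\kappa^{-2})=O(\mu^{-\hf}\la h\ra^\hf\kappa^{-1})$. By (\ref{E1}) its contribution has $L^2$-norm $\lesssim\mu^{-\hf+}$, hence $X^b$-norm $\lesssim\mu^{0+}$.\\
{\bf 2.} Outside $\cE$ we have $\kappa^2\lesssim\mu\la h\ra$, and $\la h\ra\lesssim\la m_u\ra+\la m_v\ra$ by (\ref{res}), since $C_0$ is large. With $d=\la\tau\pm|\xi|\ra$ we claim that on the support of $P_\mu$
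\begin{equation}\label{off}
\Big\|\int_{(\zeta,\omega)\notin\cE}|\omega\mp\xi^\circ|\,d^{\,b-1}\rho(\zeta,d\omega)\Big\|_{L^2}\lesssim\mu^{\hf+}\,.
\end{equation}
In fact (\ref{el1}) gives $\mu|\omega\mp\xi^\circ|^2\lesssim d+\la h\ra$. Distinguishing $d\le\mu$ and $d>\mu$ we find
\begin{align*}
|\omega\mp\xi^\circ|\,d^{\,b-1}&\lesssim\mu^{-\hf+}\big(1+\la h\ra^\hf d^{-b}\big)\\
&\lesssim\mu^{0+}\la h\ra^\hf\kappa^{-1}+\mu^{-\hf+}\big(\la m_u\ra+\la m_v\ra\big)^\hf d^{-b}\,.
\end{align*}
For the first term we use (\ref{E1}). For the second we argue by duality. If $\|w\|_\pm\le1$ and $w$ lives on the support of $P_\mu$, then by (\ref{Str})
$$\iint w(\zeta)\la m_u\ra^\hf u(\zeta'+\zeta)v(\zeta')\,d\zeta'd\zeta\le\|u\|_+\|w*v\|_{L^2}\lesssim\mu^{1+}\|u\|_+\|v\|_+\,.$$
The term with $m_v$ and the other sign in (\ref{density}) are treated in the same way. This proves (\ref{off}). By (\ref{spin}) this part of $\cG f$ has $X^b$-norm $\lesssim\mu^{0+}$.\\
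{\bf 3.} For the $M_\mu$-norm we take a second density with $\|\rho'\|=1$ and have to show
$$\iiint|\Pi_{-\omega'}\cG(\zeta)\Pi_{-\omega}|\,\rho(\zeta,d\omega)\rho'(\zeta,d\omega')\,d\zeta\lesssim\mu^{1+}\,.$$
The kernel is at most $\sum_\pm|\omega'\mp\xi^\circ||\omega\mp\xi^\circ|\la\tau\pm|\xi|\ra^{-1}$. If neither $(\zeta,\omega)$ nor $(\zeta,\omega')$ belongs to $\cE$, we therefore conclude by Cauchy-Schwarz and (\ref{off}).

Otherwise we may assume $(\zeta,\omega)\in\cE$, after passing to the adjoint. Let $\alpha=|\omega-\omega'|$, and let $h',\kappa'$ refer to $\omega'$. By (\ref{G}) the kernel is $\lesssim\alpha\kappa^{-1}+\la h\ra\kappa^{-2}$. If $\la h\ra>4\alpha\kappa$, then $\alpha\mu\le\kappa$ by the definition of $\cE$. This implies $\kappa'\le2\kappa$ and, by (\ref{el2}), $|h-h'|\le2\alpha\kappa<\hf\la h\ra$. In any case the kernel is thus
$$\lesssim\frac{\alpha}{\kappa}+\frac{\la h\ra^\hf}{\kappa}\,\frac{\la h'\ra^\hf}{\kappa'}\,,$$
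and we apply (\ref{E2}) and (\ref{E1}).
\end{proof}

We now show that the product of a beam with a wave or a beam is dominated by a density with the same directions.

\begin{prop}\label{Prop.product}
Let $\rho$ have height $\ge C_0^3\mu$ and put $\beta=1_{|\xi|\le\mu}\,\mu^{-\hf}\kappa^{-1}\rho$. Let $\psi=P_\nu\psi$ with $\nu\le4C_0\mu$. Then there is a density $\tilde\rho$ of height $\ge4C_0^2\mu$ such that for almost all $\zeta$ and all $\omega'\in S^2$
\begin{equation}\label{dom}
\iint|\omega-\omega'|\,|\widehat\psi(\zeta-\zeta_1)|\,\beta(\zeta_1,d\omega)\,d\zeta_1\le\int|\omega-\omega'|\,\tilde\rho(\zeta,d\omega)\,,
\end{equation}
and
$$\|\tilde\rho\|\lesssim\mu^{-\hf+}\,\nu^\hf\,\min(1,\nu^3/\mu)^\hf\,\|\rho\|\,\|\psi\|_{X^b+\cB_\nu}\,.$$
\end{prop}
\begin{proof}
By (\ref{box}) we may replace $\beta$ by $\mu^{-\hf}K^{-1}\rho$, where $\rho$ is a box density with parameters $(\omega_0,\ell,\mu,K)$, $\ell\ge C_0^3\mu$, and $\|u\|_+=\|v\|_+=1$. Likewise we may replace $|\widehat\psi|$ by a function $w$ of one of two kinds. Either $\|w\|_\pm=1$ and $w$ is supported in $|\xi|\le\nu$, or $w=\nu^{-\hf}K'^{-1}|\rho'|$ for a box density with parameters $(\omega_0',\ell',\nu,K')$ and $\|u'\|_+=\|v'\|_+=1$.\\
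{\bf 1.} Let $w$ be of the first kind, or of the second kind with $K'\le K$. In this case we absorb $w$ into $u$. Put $\phi=\pm|\xi|$ or $\phi=\omega_0'\cdot\xi$, respectively. Then $\|w\|_\phi\lesssim\nu^{0+}$ by (\ref{E0}), and on the support of $w$ we have $|\xi|\lesssim\nu$ and $|\xi\times\nabla\phi|\lesssim K$. These properties are invariant under reflection, so we may assume that $\rho$ carries the sign $+$. Then (\ref{dom}) is an equality for the density $\tilde\rho$ given by the pair $\mu^{-\hf}K^{-1}u*w$ and $v$.

Let $\xi_1\in\mathrm{supp}\,u$, $\xi_2\in\mathrm{supp}\,w$, and use the notation of Lemma \ref{Lemma.bil}. The value of $\tau+|\xi|$ at $\zeta_1+\zeta_2$ is $m_1+m_2+r$, where
$$r=|\xi_1+\xi_2|-|\xi_1|-\phi(\xi_2)=(\xi_1^\circ-\nabla\phi(\xi_2))\cdot\xi_2+O\big(|\xi_2\times\xi_1^\circ|^2/\ell\big)\,.$$
Since $|\xi_1^\circ-\nabla\phi|\lesssim\theta$ and $|\xi_2\times\xi_1^\circ|\lesssim K+\theta\nu$, we obtain $|r|\lesssim\theta K+\theta^2\nu$ from (\ref{el2}). Hence (\ref{bil2}), with both transverse sizes equal to $K$, gives $\|u*w\|_+\lesssim\mu^{0+}\nu^\hf K$. Trivially also $|r|\lesssim\nu$, so that (\ref{CS}) gives $\|u*w\|_+\lesssim\nu^{2+}$. As $K\ge\mu^\hf$, these two bounds yield the estimate for $\|\tilde\rho\|$.\\
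{\bf 2.} Let $w$ be of the second kind with $K'>K$. Then $\nu\gtrsim\mu^\hf$, so the minimum is $\sim1$. In this case we build two new waves. We may assume that $\rho$ and $\rho'$ carry the same sign. Then
$$(|\rho|*|\rho'|)(\zeta)=\int U(\zeta'\pm\zeta)V(\zeta')\,d\zeta'\,,\qquad U=u*u'\,,\quad V=v*v'\,.$$
Let $\omega_1=\omega_0$ and choose $\omega_2\in S^2$ with $|\omega_2-\omega_0|=K/\ell$. For $k=1,2$ the function $p_k(\xi)=|\xi|-\omega_k\cdot\xi$ is convex. Let $c_k=p_k(\xi_*)$ be its minimum on the second box, and let $\theta$ belong to $\phi=|\xi|$. For $\xi_2$ in the second box we have $|\xi_2-\xi_*|\lesssim\nu$ and $|(\xi_2-\xi_*)\times\xi_2^\circ|\lesssim K'$. So convexity and (\ref{el2}) give
$$0\le p_k(\xi_2)-c_k\le(\xi_2^\circ-\omega_k)\cdot(\xi_2-\xi_*)\lesssim\theta K'+\theta^2\nu\,.$$
For $\xi_1$ in the first box we have $p_k(\xi_1)\lesssim K^2/\ell\le\theta K'$. At the point $\zeta_1+\zeta_2$
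$$\tau+\omega_k\cdot\xi+c_k=m_1+m_2-p_k(\xi_1)-(p_k(\xi_2)-c_k)\,.$$
Consequently (\ref{bil2}) implies
$$\|\la\tau+\omega_k\cdot\xi+c_k\ra^bU\|_{L^2}+\|\la\tau+\omega_k\cdot\xi+c_k\ra^bV\|_{L^2}\lesssim\mu^{0+}(\nu KK')^\hf\,.$$
Define $U_k(\tau,\xi)=U(\tau+L-c_k,\xi-L\omega_k)$ and similarly $V_k$. Since $U$ and $V$ have bounded support, we can choose $L$ so large that on the supports of $U_k$ and $V_k$
$$|\xi|\ge4C_0^2\mu\,,\qquad p_k(\xi)\le1\,,\qquad\xi^\circ\in\Gamma_k:=\{\omega:|\omega-\omega_k|\le K/(4\ell)\}\,.$$
The density $\rho_k$ given by $U_k,V_k$ therefore has norm $\lesssim\mu^{0+}\nu KK'$. Its total mass is $|\rho|*|\rho'|$ and it is carried by $\Gamma_k$. The caps $\Gamma_1$ and $\Gamma_2$ have distance $\ge K/(2\ell)$. Thus for every $\omega$ in the support of $\rho$ and every $\omega'$
$$|\omega-\omega'|\lesssim|\omega_0-\omega'|+K/\ell\lesssim\mathrm{dist}(\omega',\Gamma_1)+\mathrm{dist}(\omega',\Gamma_2)\,.$$
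So $\tilde\rho=C(\mu\nu)^{-\hf}(KK')^{-1}(\rho_1+\rho_2)$ has the required properties.
\end{proof}

Finally we collect the properties of the norm $N_\mu$.

\begin{lemma}\label{Lemma.N}
Let $f=P_\mu f\in L^2$ and $\mu\le2\lambda$. Then
\begin{align}
\label{N1}
\|\cG f\|_{S_\mu}&\lesssim\|f\|_{N_\mu}\lesssim\|f\|_{L^2}\,,\\
\label{N2}
\|\cC f\|_{S_\mu}&\lesssim\lambda\|f\|_{N_\mu}+\|1_{|\tau|>4\lambda}\la\tau\ra^b\widehat f\|_{L^2}\,,\\
\label{N3}
\|f\|_{N_\mu}&\lesssim\lambda^{\frac\gamma2+}\big(\|f\|_{Z_\mu^*}+\lambda^{-2}\|f\|_{L^2}\big)\,.
\end{align}
\end{lemma}
\begin{proof}
The operator $\cG$ maps $X^{b-1}$ to $X^b$, and on $\cJ_\mu$ we use Proposition \ref{Prop.linear}. The same proposition for $\cG^*$ gives $\|\cG f\|_{M_\mu}\lesssim\mu^{0+}\|f\|_{Z^*_\mu}$. This proves the first inequality in (\ref{N1}), and the second follows from (\ref{emb}).

By (\ref{flip}), (\ref{emb}) and duality we have $\|\cC f\|_{M_\mu}\lesssim\mu\|f\|_{Z_\mu^*}$. In the region $|\tau|\le4\lambda$ the operator $\cC$ maps $X^{b-1}$ to $X^b$ and $\cJ_\mu$ to $\cB_\mu$ with norm $O(\lambda)$. The part $|\tau|>4\lambda$ is placed in $X^b$. This gives (\ref{N2}).

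Let $\eta$ be the bracket in (\ref{N3}). The sums $f'+f''$ with $\|f'\|_{X^{-b}}\le\eta$ and $\|f''\|_{\cJ_\mu}\le\mu^{-\gamma}\eta$ form a convex balanced subset of $P_\mu X^{-b}$. Its support function at $\psi\in P_\mu X^b$ is
$$\eta\,(\|\psi\|_{X^b}+\mu^{-\gamma}\|\psi\|_{M_\mu})\ge|\la f,\psi\ra|\,.$$
By the Hahn-Banach theorem $f$ lies in its closure. Hence $f=f'+f''$ with $\|f'\|_{X^{-b}}\le2\eta$ and $\|f''\|_{\cJ_\mu}\le\mu^{-\gamma}\eta$. By (\ref{flip}) and (\ref{emb}) we have $\|f'\|_{L^2}\lesssim\lambda^2\eta$. Now (\ref{N3}) follows from
\begin{equation}\label{interp}
\|f'\|_{X^{b-1}}\le\|f'\|_{X^{-b}}^{1-\vartheta}\|f'\|_{L^2}^\vartheta\,,\qquad\vartheta=2\delta/b\,. \qedhere
\end{equation}
\end{proof}

\section{Proof of the Theorem}
The null structure of the system is expressed by the function
$$Q(z_1,z_2,z_3)=|\det(z_1,z_2)||z_3|+|\det(z_2,z_3)||z_1|+|\det(z_3,z_1)||z_2|\,,$$
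which is a seminorm in each $z_i\in\C^2$. By (\ref{spin}) it equals
\begin{equation}\label{Q}
Q(z_1,z_2,z_3)=\tfrac12|z_1||z_2||z_3|\sum_{i<j}|\omega(z_i)-\omega(z_j)|\,.
\end{equation}
We call $\cN$ a null form, if
$$\mathcal F\cN(\psi_1,\psi_2)(\zeta)=\int_{\zeta_1+\zeta_2=\zeta}n_{\zeta_1,\zeta_2}\big(\widehat\psi_1(\zeta_1),\widehat\psi_2(\zeta_2)\big)$$
with a measurable family of real-bilinear maps $n:\C^2\times\C^2\to\C^2$ such that $|\la n(z_1,z_2),z_3\ra|\lesssim Q(z_1,z_2,z_3)$.

We expand $\Phi$ and $\Psi$ in a basis of $\mathfrak g$ and measure the coefficient matrices column by column. If $M$ has the columns $y_1,y_2$, then $M^\sharp z=(\det(z,y_2),\det(y_1,z))$. Moreover $\la M^{\sharp*}z_2,z_3\ra=\la z_2,M^\sharp z_3\ra$. Hence every column of $[{\bf A},\Phi]$ is a finite sum of null forms $\cN(\psi_1,\psi_2)$, where $\psi_1$ is a column of $\Psi$ or its reflection and $\psi_2$ is a column of $\Phi$. Since $|\la\cC z_2,z_3\ra|=|\det(z_2,z_3)|$, every column of $[A_j,\Psi]$ is a finite sum of terms $\cC\cN(\psi_1,\psi_2)$, with $\psi_1$ as before and $\psi_2$ a column of $\Psi$.

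\begin{proof}[{\bf Proof of Theorem \ref{Theorem}}]
{\bf Construction of the solution:} We replace $(a,e)$ by $(Ta(Tx),T^2e(Tx))$. Because $s\le\frac34$ and $T\le1$, this reduces the theorem to the case
$$T=1\,,\qquad\|a\|_{\cH^s}+\|e\|_{H^{s-1}}\le\varepsilon\,,$$
where $\varepsilon\lesssim c^{s-\hf}$ is as small as we like. The $L^2$-norm of $a$ is finite, but not small.

We first fix the gauge of the data, similarly to \cite{T}. For $g=\exp V$ with $\mathfrak g$-valued $V=P_hV\in H^{s+1}$ the transformed potential is $a-\nabla V+\mathcal R(V,a)$. Here $\mathcal R$ is a power series whose terms are at least quadratic and contain $V$. By (\ref{SML}) the equation
\begin{equation}\label{V}
V=P_h\Delta^{-1}\dv(a+\mathcal R(V,a))
\end{equation}
is solved by contraction in a ball of radius $O(\varepsilon)$ of $H^{s+1}$. The solution vanishes if $P_h\dv a=0$. Both $g-1$ and $g\cdot(a,e)\in\cD^s$ are Lipschitz functions of $(a,e)$, and the new data have size $O(\varepsilon)$ in $\cH^s\times H^{s-1}$. So we may assume $P_h\dv a=0$. Note that $\|\Phi_0\|_{H^{s-1}}\lesssim\varepsilon$.

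Let $\chi\in C_0^\infty(\R)$ be real and equal to $1$ on $[-1,1]$. We replace (\ref{S1}) by
\begin{equation}\label{S1'}
\Phi=\chi e^t\,\Theta+\chi\,e^{-t\sigma\cdot\nabla}(\Phi_0-\Theta(0))\,,\qquad\Theta=-\cG[{\bf A},\chi e^{-t}\Phi]\,,
\end{equation}
which implies (\ref{S1}) for $|t|\le1$, and we multiply the right hand side of (\ref{S3}) by $\chi$. We want to solve this system for $(\Phi,\Psi)\in S^{s-1}\times\cS^s$.

Since $\chi e^{-t\sigma\cdot\nabla}f=\cG((\chi+\chi')e^{-t\sigma\cdot\nabla}f)$, this function has $S^{s-1}$-norm $\lesssim\|f\|_{H^{s-1}}$ by (\ref{N1}). The operator $P_h\Delta^{-1}\partial_j$ maps $S^{s-1}$ to $S^s$. The time integral in (\ref{S3}), multiplied by $\chi$, is bounded in $H^1_tL^2_x$ by (\ref{SML}). Thus it only remains to prove for all null forms
\begin{align}
\label{A}
\|\cG\cN(\psi_1,\psi_2)\|_{S^{s-1}}&\lesssim\|\psi_1\|_{\cS^s}\|\psi_2\|_{S^{s-1}}\,,\\
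\label{B}
\|\cC\cN(\psi_1,\psi_2)\|_{S^{s-1}}&\lesssim\|\psi_1\|_{\cS^s}\|\psi_2\|_{\cS^s}\,.
\end{align}
Indeed, the only terms which are linear in the unknowns are those with $\Phi$ and $E$ in (\ref{S2}),(\ref{S3}). With the norm $C\|\Phi\|_{S^{s-1}}+\|\Psi\|_{\cS^s}$, $C$ large, we therefore obtain a contraction in a ball of radius $O(\varepsilon)$. Its fixed point is a Lipschitz function of the data with values in $C^0H^{s-1}\times C^0\cH^s$, and by (\ref{S3}) also with values in $C^0H^{s-1}\times C^0H^s$.

We deduce (\ref{A}) and (\ref{B}) from two trilinear estimates. Let $\psi_i=P_{\mu_i}\psi_i$, where $\mu_1\ge\mu_2\ge\mu_3$, and
$$I=\int_*Q\big(\widehat\psi_1(\zeta_1),\widehat\psi_2(\zeta_2),\widehat\psi_3(\zeta_3)\big)\,,$$
the integral being taken over $\zeta_1+\zeta_2+\zeta_3=0$. It vanishes unless $\mu_1\le2\mu_2$. We claim
\begin{align}
\label{T1}
I&\lesssim\mu_3^{\hf+2\gamma}\,\|\psi_1\|_{X^b}\|\psi_2\|_{X^b}\|\psi_3\|_{Z_{\mu_3}}\qquad\mbox{if }\mu_2\ge2C_0\mu_3\,,\\
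\label{T2}
I&\lesssim\mu_1^{0+}\mu_3^{\hf+3\gamma}\,\prod_{i=1}^3\|\psi_i\|_{Z_{\mu_i}}\,.
\end{align}
When $\psi_i$ is measured in $X^b$, we may assume $\widehat\psi_i=\Pi_{\omega_i}\widehat\psi_i$ with $\omega_i=\pm_i\xi_i^\circ$. We then write $w_i=|\widehat\psi_i|$ and $m_i=\tau_i\pm_i|\xi_i|$. The norms on the right hand sides are normalized to $1$.
\vspace{0.5em}\\
{\bf Proof of (\ref{T1}):}\\
{\bf 1.} The signs are opposite, say $\pm_1=+$ and $\pm_2=-$. By (\ref{Q}) and the triangle inequality
$$Q\lesssim w_1w_2\big(|\Pi_{-\omega_1}\widehat\psi_3|+|\Pi_{-\omega_2}\widehat\psi_3|\big)\,.$$
The integral of the first term is $\iint|\Pi_{-\omega}\widehat\psi_3|\,\rho(\zeta,d\omega)d\zeta$ for the density with $v=w_1$, $u=w_2(-\,\cdot)$ and the sign $+$. The second term has the same form with $v=w_2(-\,\cdot)$, $u=w_1$ and the sign $-$. Both densities have height $\ge C_0\mu_3$. Thus $I\lesssim\mu_3^\hf\|\psi_3\|_{M_{\mu_3}}\le\mu_3^{\hf+\gamma}$.\\
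{\bf 2.} The signs are equal. Then $|m_1+m_2+\tau_3|=|\xi_1|+|\xi_2|\ge\mu_2$. If $|m_1|\ge\mu_2/3$, then (\ref{Str}) and (\ref{emb}) give
$$I\lesssim\mu_2^{-\hf}\,\|w_2*|\widehat\psi_3|\|_{L^2}\lesssim\mu_3^{\hf+}\,.$$
The case $|m_2|\ge\mu_2/3$ is the same. If $|\tau_3|\ge\mu_2/3$, the same two estimates give
$$I\lesssim\mu_2^{-\hf}\mu_3^{0+}\,\|w_1*w_2\|_{L^2(|\xi|\le\mu_3)}\lesssim\mu_3^{\hf+}\,.$$
{\bf Proof of (\ref{T2}):} By Lemma \ref{Lemma.height} each $\psi_i$ is the sum of a function in $X^b$ and a beam of height $\ge C_0^3\mu_i$, with norms $\lesssim\mu_i^{0+}$. By (\ref{emb}) both parts have $M_{\mu_i}$-norm $\lesssim\mu_i^\gamma$. We may assume that each $\psi_i$ is one of these parts.\\
{\bf 1.} Some $\psi_i$ with $\mu_i\ge\mu_1/(4C_0)$ is a beam. Let $j,k$ be the other two indices. If $z_i$ has the direction $\omega$, then by (\ref{Q})
$$Q(z_1,z_2,z_3)\lesssim|z_i|\big(|\Pi_{-\omega}z_j||z_k|+|z_j||\Pi_{-\omega}z_k|\big)\,.$$
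We insert the integral which represents $\psi_i$. With $\beta$ as in Proposition \ref{Prop.product} we find that $I$ is bounded by
$$\int_*\int|\Pi_{-\omega}\widehat\psi_j(\zeta_j)|\,|\widehat\psi_k(\zeta_k)|\,\beta(\zeta_i,d\omega)$$
plus the same term with $j$ and $k$ exchanged. We apply (\ref{dom}) with $\psi=\psi_k$, $\zeta=-\zeta_j$ and $\omega'=\omega(\widehat\psi_j(\zeta_j))$. Since $\tilde\rho$ has height $\ge C_0\mu_j$, the displayed term is at most
$$\mu_j^\hf\|\psi_j\|_{M_{\mu_j}}\|\tilde\rho\|\lesssim\mu_1^{0+}\Big(\frac{\mu_j\mu_k}{\mu_i}\Big)^\hf\mu_j^\gamma\,\min\Big(1,\frac{\mu_k^3}{\mu_1}\Big)^\hf\,.$$
Here $\mu_j\mu_k/\mu_i\sim\mu_3$, and one of $\mu_j,\mu_k$ is $\sim\mu_3$. If it is $\mu_j$, we bound the last factor by $1$. If it is $\mu_k$, we bound it by $(\mu_k^3/\mu_1)^\gamma$. Either way (\ref{T2}) follows.\\
{\bf 2.} Case 1 does not occur and $\mu_3<\mu_1/(4C_0)$. Then $\psi_1,\psi_2\in X^b$, and (\ref{T1}) applies.\\
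{\bf 3.} Case 1 does not occur and $\mu_3\ge\mu_1/(4C_0)$. Then all three functions belong to $X^b$. With $p_i=\pm_i|\xi_i|$ we have
$$|p_1p_2|\,|\omega_1-\omega_2|^2=|(p_1+p_2)^2-p_3^2|\lesssim\mu_1|m_1+m_2+m_3|\,,$$
and similarly for the other pairs. Hence $Q\lesssim\mu_1^{-\hf}\sum_i\la m_i\ra^\hf\,w_1w_2w_3$, which is trivial if $\mu_1\sim1$. We place $\la m_i\ra^\hf w_i$ in $L^2$ and apply (\ref{Str}) to the other two factors. This gives $I\lesssim\mu_1^{\hf+}$.
\vspace{0.5em}\\
{\bf Proof of (\ref{A}) and (\ref{B}):} Let $\psi_1,\psi_2$ now have the frequencies $\lambda\ge\nu$, with $\|\psi_1\|_{S_\lambda}=\|\psi_2\|_{S_\nu}=1$. The order is irrelevant, because $Q$ is symmetric. Let $f=P_\mu\cN(\psi_1,\psi_2)$, so that $\mu\le2\lambda$. We first show
\begin{equation}\label{dyadic}
\|f\|_{N_\mu}\lesssim\nu^{4\gamma}\min(\mu,\nu)^\hf\,.
\end{equation}
By (\ref{T2}), (\ref{CS}) and (\ref{emb}) we have
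\begin{equation}\label{Z}
\|f\|_{Z_\mu^*}+\lambda^{-2}\|f\|_{L^2}\lesssim\lambda^{0+}\min(\mu,\nu)^{\hf+3\gamma}\|\psi_1\|_{Z_\lambda}\|\psi_2\|_{Z_\nu}\,.
\end{equation}
If $\nu\ge\lambda/(4C_0)$, then (\ref{dyadic}) follows from (\ref{N3}). Otherwise $\mu\ge\lambda/2$, and we split $\psi_1=\psi'+\psi''$ with $\|\psi'\|_{X^b}+\lambda^\gamma\|\psi''\|_{\cB_\lambda}\le2$. By (\ref{emb}) we have $\|\psi''\|_{Z_\lambda}\lesssim\lambda^{-\gamma}$ and $\|\psi'\|_{Z_\lambda}\lesssim1$. For $\psi''$ we use (\ref{Z}) and (\ref{N3}) again. The contribution of $\psi'$ has $X^{-b}$-norm $\lesssim\nu^{\hf+2\gamma}$ by (\ref{T1}) and $L^2$-norm $\lesssim\nu^{\frac32}$ by (\ref{CS}). By (\ref{interp}) its $X^{b-1}$-norm is $\lesssim\nu^{\hf+3\gamma}$. Its $Z_\mu^*$-norm is given by (\ref{Z}), where the loss $\lambda^{0+}$ is absorbed by the weight $\mu^{-\frac\gamma2}$. This proves (\ref{dyadic}).

If $|\tau|>4\lambda$, then one of the two inputs has $|\tau_i|\ge|\tau|/2>2\lambda$. So (\ref{CS}) and (\ref{emb}) give
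\begin{equation}\label{hightau}
\|1_{|\tau|>4\lambda}\la\tau\ra^b\widehat f\|_{L^2}\lesssim\min(\mu,\nu)^{\frac32}\,.
\end{equation}
By (\ref{N1}) and (\ref{N2}) we arrive at
\begin{equation}\label{final}
\|\cG f\|_{S_\mu}+\lambda^{-1}\|\cC f\|_{S_\mu}\lesssim\nu^{4\gamma}\min(\mu,\nu)^\hf\,.
\end{equation}

Next let $\nu=1$ and assume only $\||\nabla|^{\frac34}\psi_2\|_{X^b}=1$. Then $\|\la\tau\ra^b\widehat\psi_2\|_{L^1_\xi L^2_\tau}\lesssim1$. Young's inequality gives $\|f\|_{L^2}\lesssim1$ and (\ref{hightau}), so (\ref{final}) remains true. If $\lambda=\nu=1$ and both inputs are normalized in this way, then $\|\la\tau\ra^b\widehat f\|_{L^2}\lesssim1$, because $H^b(\R)$ is an algebra and $\dot H^{\frac34}\subset L^4$. This also implies (\ref{final}).

It remains to insert the Sobolev weights and to sum. If $\nu\ll\lambda\sim\mu$, the constant in the dyadic version of (\ref{A}) or (\ref{B}) is $\lesssim\nu^{\hf-s+4\gamma}$, whichever input has the lower frequency. If $\nu\sim\lambda$, it is $\lesssim\mu^{s-\hf}\nu^{1-2s+4\gamma}$. Both are summable, so (\ref{A}) and (\ref{B}) follow. We note that there is room for an additional factor $\nu^\gamma$.
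\vspace{1em}\\
{\bf Proof of part 2:}\\
{\bf Step 1:} Higher regularity.\\
Let $k=r-s$ and $\Lambda(\xi)=(1+|\xi|/L)^k$ with $L=1+k\,2^{k/\gamma}$. For $|\xi_2|\le|\xi_1|$ we have
$$\Lambda(\xi_1+\xi_2)/\Lambda(\xi_1)\le\min(2^k,e^{k|\xi_2|/L})\le3\la\xi_2\ra^\gamma\,.$$
Null forms may be multiplied by bounded symbols, and the factor $\la\xi_2\ra^\gamma$ is harmless in (\ref{A}), (\ref{B}) and (\ref{SML}). So each of these bilinear estimates also holds in the form
$$\|\Lambda(uv)\|\lesssim\|\Lambda u\|\,\|v\|+\|u\|\,\|\Lambda v\|$$
in the respective norms, with a constant independent of $r$. Hence the iterations for (\ref{V}) and for $(\Phi,\Psi)$ converge with $r$ in place of $s$ for the same $\varepsilon$, and the limits are Lipschitz on bounded sets of data.

For data in $\cD^\infty$ we obtain $\Phi,\Psi\in C^0([-1,1],H^\infty)$. Equations (\ref{S1}) and (\ref{S3}) give one more time derivative of $\Phi$ and $P_1\Psi$. By the implicit function theorem, applied in the same weighted norms, (\ref{S2}) determines $P_h\Psi(t)$ as a smooth function of $\Phi(t)$ and $P_1\Psi(t)$. By induction $\Phi,\Psi\in C^\infty([-1,1],H^\infty)$.\\
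{\bf Step 2:} For data in $\cD^\infty$ the potential $A$ in (\ref{defA}) solves the Cauchy problem.\\
Put $W=E-iB$, $E'=E-E^A$ and $B'=B-B^A$. We have to show that $\varphi$, $E'$ and $B'$ vanish. Since $(\Phi\sigma_j)^\sharp=\sigma_j(\sigma\cdot W-\varphi)$, we have
$$\re\,\partial_j(\Phi\sigma_j)^\sharp=\dv E+\sigma\cdot(\curl B-\nabla\varphi_1)\,.$$
Thus (\ref{S2}) implies
\begin{align}
\nonumber
P_h\big(\Delta A_0+\partial_j[A_j,A_0]+\dv E\big)&=0\,,\\
\label{ell}
P_h\big(\Delta A+\partial_j[A_j,A]+\curl B-\nabla\varphi_1\big)&=0\,,
\end{align}
where $A=(A_1,A_2,A_3)$. These equations can be written as
$$P_h(\dv E'+\partial_t\dv A)=0\,,\qquad P_h\big(\curl B'+\nabla(\dv A-\varphi_1)\big)=0\,.$$
From (\ref{S3}) we read off $P_1A_0=0$, $P_1A(0)=P_1a$ and $P_1E'=0$. Altogether
\begin{equation}\label{c1}
P_h\dv A=P_h\varphi_1\,,\quad P_h\curl B'=0\,,\quad P_h\dv E'=-P_h\partial_t\varphi_1\,,\quad P_1E'=0\,.
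\end{equation}
Equation (\ref{S1}) means
\begin{equation}\label{Weyl}
D_0\varphi+D\cdot W=0\,,\qquad D_0W+D\varphi+iD\times W=0\,.
\end{equation}
Its imaginary part and the Bianchi identity give
\begin{equation}\label{c2}
D\cdot B'=D_0\varphi_2\,,\qquad D_0B'-D\times E'=D\varphi_2\,.
\end{equation}
We apply $D_0$ to the first equation in (\ref{Weyl}) and use the second. Because $[W_j,W_j]=0$, this yields
\begin{equation}\label{c3}
(D_0^2-D_jD_j)\varphi=-[E^A_j-iB^A_j,W_j]=[E_j'-iB_j',W_j]\,.
\end{equation}

At $t=0$ we have $\varphi=0$ and $B=B^a$, so both $A(0)$ and $a$ solve (\ref{ell}). By (\ref{SML}) their difference fulfills $\|A(0)-a\|_{H^s}\lesssim\varepsilon\|A(0)-a\|_{H^s}$. Hence $A(0)=a$ and $B'(0)=0$. Moreover $D_0\varphi(0)=0$ by (\ref{Weyl}) and (\ref{Gauss}). So the function
$$Y(t)=\|\varphi(t)\|_{H^1}+\|\partial_t\varphi(t)\|_{L^2}+\|P_1B'(t)\|_{L^2}$$
vanishes at $t=0$. By (\ref{c1}) and (\ref{c2}) we control divergence and curl of $P_hE'$ and $P_hB'$ in $H^{-1}$. For $\curl E'$ we project onto divergence-free fields, which removes the gradient $\partial_tP_hB'$. Using (\ref{SML}) with $k=0$ we obtain
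$$\|E'\|_{L^2}+\|B'\|_{L^2}\lesssim Y+\varepsilon(\|E'\|_{L^2}+\|B'\|_{L^2})\,,$$
so that the left hand side is $\lesssim Y$. The energy inequality for (\ref{c3}) and the low frequency part of (\ref{c2}) now give $Y(t)\le C|\int_0^tY\,dt'|$, where $C$ depends on the smooth solution. Thus $\varphi$, $E'$ and $B'$ vanish. The real part of (\ref{Weyl}) is then (\ref{YM}), and (\ref{gauge}) holds by (\ref{c1}).\\
{\bf Step 3:} Uniqueness.\\
Let $A'\in C^\infty([-1,1],H^\infty)$ be another solution of (\ref{YM}),(\ref{gauge}) with the same data. Solving $\partial_tg=gA_0$, $g(0)=1$, transforms $A$ into the temporal gauge, and likewise for $A'$. In that gauge smooth solutions are unique \cite{EM}. Hence $A'$ is the transform of $A$ by some $1+y$ with $y\in C^\infty([-1,1],H^\infty)$ and $y(0)=0$, that is
$$\partial_\alpha y=A_\alpha-A'_\alpha+yA_\alpha-A'_\alpha y\,.$$
By (\ref{gauge}) this implies
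$$P_h\Delta y=P_h\partial_j(yA_j-A_j'y)\,,\qquad\partial_tP_1y=P_1(yA_0-A_0'y)\,.$$
As long as $\|A_j'-A_j\|_{\cH^s}\le\varepsilon$, the first equation and (\ref{SML}) give $\|y\|_{H^1}\lesssim\|P_1y\|_{L^2}$, and then the second gives $y=0$ by Gronwall's lemma. By continuity $A'=A$ on $[-1,1]$.
\vspace{1em}\\
{\bf Proof of part 3 and conclusion of part 1:} Let $(a,e)\in\cD^s$ be rescaled as above. Choose $(a^n,e^n)\in H^\infty\times H^\infty$ converging to $(a,e)$ in $H^s\times H^{s-1}$, and let $D^n$ be the covariant derivative of $a^n$. We have to correct the error $q^n=D^n\cdot e^n$, which tends to $0$ in $H^{s-2}$.

By (\ref{SML}) the equation $y^n=-P_h\nabla\Delta^{-1}(q^n+[a^n_j,y^n_j])$ has a solution with $y^n\to0$ in $H^{s-1}$, and the equation shows that $y^n\in H^\infty$. The remaining error is
$$\tilde q^n=D^n\cdot(e^n+y^n)=P_1\big(\dv(e^n-e)+[a_j^n,e_j^n+y_j^n]-[a_j,e_j]\big)\,.$$
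Since $s>\hf$, the Fourier transform of a product of functions in $H^s$ and $H^{s-1}$ is bounded on $|\xi|\le1$ by the product of their norms. Hence $\tilde q^n\to0$ in $\dot H^{-1}$.

We equip $\mathfrak g$ with an invariant scalar product. The inequalities of Kato and Sobolev give $\|u\|_{L^6}\lesssim\|D^nu\|_{L^2}$, so that
$$\|\nabla u\|_{L^2}\lesssim(1+\|a^n\|_{L^3})\|D^nu\|_{L^2}\,.$$
By the Lax-Milgram theorem there is $u^n\in\dot H^1$ with $D^n\cdot D^nu^n=-\tilde q^n$, and $D^nu^n\to0$ in $L^2\subset H^{s-1}$. Elliptic regularity gives $D^nu^n\in H^\infty$. Thus $(a^n,e^n+y^n+D^nu^n)$ belongs to $\cD^\infty$ and converges to $(a,e)$. This proves the density.

By the Lipschitz dependence of $g$ and $(\Phi,\Psi)$, the corresponding smooth solutions and their curvatures converge in $C^0([-1,1],H^s)$ and $C^0([-1,1],H^{s-1})$ to the fields $A$ and $(E,B)$ constructed from $(a,e)$. By (\ref{SML}) we can pass to the limit in the definition of the curvature, in (\ref{YM}), in (\ref{gauge}) and in the initial conditions. This completes the proof of the theorem.
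\end{proof}

\end{document}
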